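\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bC{\mathbb{C}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\bE{\mathbb{E}}
\def\cP{\mathcal{P}}
\def\cL{\mathcal{L}}
\def\cE{\mathcal{E}}
\def\HH{\mathbf{H}}
\def\II{\mathbf{I}}

\begin{document}

\title[Directions in Cartesian products]{Directions in Cartesian products and the sum-product problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two estimates for directions in Cartesian products of complex sets. The first extends Solymosi's inequality to lines that need not be concurrent, in every dimension. In the plane it shows that the $k$-rich lines of $A\times B$ have
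\[
\lesssim |A-A|\,|B-B|\,k^{-2}
\]
different finite non-zero slopes. In its full form it is sharp for both arithmetic and geometric progressions. The second states that
\[
\max_{d\in D}|(A+d)/(A+d)|\gtrsim |A|^{3/2}|D|^{1/2}\qquad (2\le |D|\le |A|).
\]
Both follow from one principle, proved with the product formula: the coordinates of the difference of two points on a $k$-rich line share about $\log k$ of information. As a by-product, $\max\{|A\pm A|,|AA|\}\gtrsim |A|^{63/46}$.
\end{abstract}

\maketitle

\section{Introduction}

Most sum-product estimates come from counting the lines that are \emph{$k$-rich} in a Cartesian product, that is, contain at least $k$ of its points. There are two standard tools. The first is due to Szemer\'edi and Trotter \cite{ST}, and over $\bC$ to T\'oth \cite{Toth} and Zahl \cite{Zahl}.

\begin{theorem}[Szemer\'edi--Trotter]\label{thm_ST}
A finite set $\cP$ of points and a finite set $\cL$ of lines in $\bC^2$ have $O(|\cP|^{2/3}|\cL|^{2/3}+|\cP|+|\cL|)$ incidences.
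\end{theorem}

The second is Solymosi's inequality \cite{Sol09}: for sets $A,B$ of positive reals,
\begin{equation}\label{eq_Sol}
\sum_{\lambda}|A\cap\lambda B|^2\lesssim |A+A|\,|B+B|.
\end{equation}
Throughout, $a\lesssim b$ means that $a\ll_\varepsilon n^{\varepsilon}b$ for every $\varepsilon>0$, where $n$ bounds the cardinalities of the given sets. Quotients with zero denominator are omitted from ratio sets.

Solymosi adds points on neighbouring rays, so his proof needs concurrent lines and works only for sums. Also, \eqref{eq_Sol} is sharp for arithmetic progressions but loses a factor $|A|$ for geometric ones. Our first theorem allows arbitrary lines, treats differences, and recovers the lost factor.

\begin{theorem}\label{thm_dir}
Fix $j\ge1$, and let $A_1,\ldots,A_j\subseteq\bC$ be finite. Let $\cL$ be a set of pairwise non-parallel lines in $\bC^j$, on each of which no coordinate is constant. For $l\in\cL$, let $\Theta_l\subseteq\bC^\times$ be a set of at least two first coordinates of points of $l\cap(A_1\times\cdots\times A_j)$. Then
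\begin{equation}\label{eq_dir}
\sum_{l\in\cL}\frac{|\Theta_l|^{j+2}}{|\Theta_l/\Theta_l|}\lesssim \prod_{i=1}^j|A_i-A_i|.
\end{equation}
If all the lines contain the origin, the same bound holds with $\prod_i|A_i+A_i|$ on the right.
\end{theorem}

Each summand is at least $|\Theta_l|^j$. So the case $j=2$ contains a maximal form of \eqref{eq_Sol}:
\[
\#\Big\{\lambda\ne0:\ \max_{b\in\bC}|A\cap(\lambda B+b)|\ge k\Big\}\lesssim \frac{|A-A|\,|B-B|}{k^2}\qquad(k\ge2).
\]
Taking lines through the origin, we see that there are $\lesssim|A\pm A|^j$ matrices of size $j\times j$ and rank one with entries in $A\subseteq\bC^\times$. For $j=2$ and the plus sign, this is \eqref{eq_Sol} with $B=A$.

The estimate \eqref{eq_dir} is sharp at both ends of the sum-product spectrum. Let $A_i=\{1,\ldots,n\}$, $j\ge2$ and $2\le k\le n$. Then $\gg(n/k)^j$ lines through the origin are $k$-rich, and they contribute $\gg n^j$. Now let $A_i=\{2,4,\ldots,2^n\}$. Then $\gg n^{j-1}$ lines through the origin have $|\Theta_l|\gg n$ and $|\Theta_l/\Theta_l|\le2n$, and they contribute $\gg n^{2j}$.

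\medskip

Our second estimate concerns the directions in which $A\times A$ is seen from points of the diagonal, or equivalently the ratio sets of translates of $A$.

\begin{theorem}\label{thm_shift}
Let $A,D\subseteq\bC$ be finite sets with $2\le|D|\le|A|$. Then there is some $d\in D$ such that
\begin{equation}\label{eq_shift}
|(A+d)/(A+d)|\gtrsim|A|^{3/2}|D|^{1/2}.
\end{equation}
Moreover, for any two distinct $d,d'\in\bC$,
\begin{equation}\label{eq_two}
|(A+d)/(A+d)|\cdot|(A+d')/(A+d')|\gtrsim|A|^3.
\end{equation}
\end{theorem}

A direct application of Theorem \ref{thm_ST} gives $|A||D|^{1/2}$ in \eqref{eq_shift}, so we gain a factor $|A|^{1/2}$ throughout the range. A geometric progression shows that \eqref{eq_two} is sharp. For $|D|=|A|^\alpha$, the exponent in \eqref{eq_shift} is $2-(1-\alpha)/2$. This may be compared with the sets of Fang, He and Zhu \cite{FHZ}, for which all the product sets $(A+d)(A+d)$, $d\in D$, have at most $|A|^{2-c(1-\alpha)}$ elements (see also \cite{RSW}).

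\medskip

We turn to the sum-product problem itself. Erd\H os and Szemer\'edi \cite{ES} asked whether $\max\{|A+A|,|AA|\}\gtrsim|A|^2$. Elekes \cite{Ele} deduced the exponent $5/4$ from Theorem \ref{thm_ST}, and \eqref{eq_Sol} gives $4/3$. Konyagin and Shkredov \cite{KS} were the first to pass $4/3$. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} recently showed that the exponent $2$ is false over $\bR$. The best bounds we know are those of Jia and Shen \cite{JS}, who place the real exponent between $1.338794$ and $1.897789$.

Difference sets have been harder, since \eqref{eq_Sol} does not apply to them. Xue \cite{Xue}, whose paper was our starting point, used asymmetric incidence bounds and third moments to obtain the exponents $1+105/347$ for differences and products and $1+15/49$ for differences and ratios. A central quantity in that paper, and in Bloom's \cite{Blo}, is
\[
d_3^\times(A)=\sup_{T}\frac{1}{|A||T|^2}\sum_w|A\cap wT|^3,
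\]
where $T$ runs over the finite non-empty subsets of $\bC^\times$. Theorem \ref{thm_ST} gives $d_3^\times(A)\lesssim(|A\pm A|/|A|)^2$. Our method removes the square.

\begin{theorem}\label{thm_sp}
Let $A\subseteq\bC^\times$ be finite. For either choice of sign,
\[
|A\pm A|\,|A/A|\gtrsim|A|^3,\qquad d_3^\times(A)\lesssim\frac{|A\pm A|}{|A|},
\]
and
\[
\max\{|A\pm A|,|AA|\}\gtrsim|A|^{63/46}.
\]
\end{theorem}

Here $63/46=1.3695\ldots$. We have not tried to optimize this exponent, and we do not reach $3/2$ for product sets (see Remark \ref{rem}).

\medskip

All three theorems rest on Proposition \ref{prop}. Suppose that two random points of a $k$-rich line differ by $(u_1,\ldots,u_j)$. The $u_i$ are multiples of one difference $x-y$, so the primes dividing $x-y$ should be visible in each of them. The proposition turns this into a random label which carries about $\log k$ of information and can be guessed from any single $u_i$. The guess is made \emph{without knowing the line}, and this is what lets us sum over many lines or many translates.

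The idea of attacking a problem of this kind by specializing to a number field, and combining the product formula with positivity at all places, is due to OpenAI's work on pinned distances \cite{OAI}. We use no result from that paper. We smooth point masses in the spirit of Favre and Rivera-Letelier \cite{FRL}. Lemma \ref{lem_guess} uses ball growing, as in the theory of metric embeddings \cite{FRT}, and Lemma \ref{lem_BZ} is a crude form of an inequality of Beukers and Zagier \cite{BZ}.

In Section 2 we state the proposition and deduce Theorems \ref{thm_dir} and \ref{thm_shift}. Theorem \ref{thm_sp} is proved in Section 3. Section 4 contains four lemmas on heights, and Section 5 the proof of the proposition.

\section{Two estimates for directions}

We may assume that all the numbers in our theorems lie in a number field $K$. Indeed, consider the $\bQ$-algebra generated by the finitely many numbers involved and by the inverses of the finitely many expressions that must stay non-zero. By the Nullstellensatz it has a homomorphism to $\overline{\bQ}$, and this preserves the relevant incidences and cardinalities. No constant below depends on $K$.

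Let $Z\subseteq K^\times$ be finite, and let $X,Y\subseteq K$ be non-empty with $X-Y\subseteq Z$. In particular, $X$ and $Y$ are disjoint. A \emph{copy} of $X-Y$ is a map $\varphi:X\times Y\to Z^2$ of the form
\[
\varphi(x,y)=\big(\alpha(y)(x-y),\ \beta(x)(x-y)\big),
\]
where $\alpha:Y\to K^\times$ and $\beta:X\to K^\times$ are arbitrary. We need two kinds of copies. If $\alpha=\beta=a$ is constant, we identify $\varphi$ with $a(x-y)$. If $\alpha(y)=1/(y+d)$ and $\beta(x)=1/(x+d)$, then $\varphi=(\rho-1,1-1/\rho)$ with $\rho=(x+d)/(y+d)$, and we identify $\varphi$ with $\rho$.

\begin{proposition}\label{prop}
Let $0<\varepsilon<1$ and $r\ge1$, and let $N$ be large in terms of $\varepsilon$ and $r$. Let $Z\subseteq K^\times$ with $|Z|\le N$. There are a countable set $\Omega$ and functions $Q_\zeta:\Omega\to[0,1]$ $(\zeta\in Z^2)$, each of total mass at most $1$, with the following property. Whenever $X-Y\subseteq Z$ and $\varphi_1,\ldots,\varphi_r$ are copies of $X-Y$, there is a finitely supported $\pi:X\times Y\times\Omega\to[0,1]$ such that
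\begin{itemize}
\item[(i)] $\sum_{x,y,p}\pi(x,y,p)\ge N^{-\varepsilon}|X||Y|$;
\item[(ii)] $\pi(x,y,p)\le Q_{\varphi_i(x,y)}(p)$ for all $x,y,p,i$;
\item[(iii)] for each $p$, at most $N^\varepsilon(|X|+|Y|)$ pairs $(x,y)$ have $\pi(x,y,p)>0$.
\end{itemize}
\end{proposition}

We stress that the functions $Q_\zeta$ do not depend on $X$ and $Y$. In each application, $Z$ consists of all the components of the copies in use, and $N=n^{O(1)}$. We write $\HH$ for Shannon entropy and $\II$ for mutual information.

\begin{lemma}\label{lem_ent}
With $Z$ and $N$ as above, let $(X_w,Y_w)_{w\in W}$ be a finite non-empty family with $X_w-Y_w\subseteq Z$ and $m/3\le|X_w|,|Y_w|\le2m$. Suppose that $r$ copies of each $X_w-Y_w$ are given. Then there is a random triple $(w,x,y)$, with $w$ uniform on $W$ and $(x,y)\in X_w\times Y_w$, such that
\begin{equation}\label{eq_ent1}
\HH(x,y\mid w)\ge2\log m-O(\varepsilon\log N).
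\end{equation}
Moreover, if $\varphi_i$ denotes the value of the $i$-th copy at this triple, then for every non-empty $S\subseteq\{1,\ldots,r\}$,
\begin{equation}\label{eq_ent2}
\sum_{i\in S}\HH(\varphi_i)\ge\HH\big((\varphi_i)_{i\in S}\big)+(|S|-1)\log m-O_r(\varepsilon\log N).
\end{equation}
The inequality \eqref{eq_ent2} also holds with all entropies conditioned on $w$.
\end{lemma}

\begin{proof}
Take $\pi_w$ from Proposition \ref{prop}. By (ii), the mass $\sum_p\pi_w(x,y,p)$ of a pair is at most $1$. By (i), it is at least $N^{-\varepsilon}/2$ for at least $N^{-\varepsilon}|X_w||Y_w|/2$ pairs. Given $w$, choose $(x,y)$ uniformly among these pairs, and then choose $p$ with probability proportional to $\pi_w(x,y,p)$. This gives \eqref{eq_ent1}.

Put $E=(w,x,y)$. By \eqref{eq_ent1} and (iii),
\[
\II(p;E)\ge\II(p;E\mid w)\ge\log m-O(\varepsilon\log N).
\]
By Gibbs' inequality and (ii),
\[
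\II(p;E\mid\varphi_i,w)\le\II(p;E\mid\varphi_i)\le\bE\log\frac{\mathbb P(p\mid E)}{Q_{\varphi_i}(p)}\le\log(2N^\varepsilon).
\]
Hence $\HH(\varphi_i)\ge\HH(\varphi_i\mid p)+\II(p;E)-\log(2N^\varepsilon)$. Sum this over $i\in S$, and use
\[
\sum_{i\in S}\HH(\varphi_i\mid p)\ge\HH\big((\varphi_i)_{i\in S}\mid p\big)\ge\HH\big((\varphi_i)_{i\in S}\big)-\II(p;E).
\]
This proves \eqref{eq_ent2}. The same computation works conditionally on $w$.
\end{proof}

Let $\Theta\subseteq K^\times$ have at least two elements. We \emph{split} it into a pair $(X,Y)$ as follows. When we deal with differences, $X$ and $Y$ are disjoint subsets of $\Theta$ of size $\lfloor|\Theta|/2\rfloor$. When we deal with sums, $X$ is a subset of $\Theta$ with $|X|\ge|\Theta|/2$ and $X\cap(-X)=\emptyset$, and $Y=-X$. In both cases $x-y$ is a non-zero element of $\Theta\pm\Theta$, and $x/y$ takes at most $|\Theta/\Theta|$ values. The two numbers $x-y$ and $x/y$ determine $(x,y)$.

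\begin{proof}[Proof of Theorem \ref{thm_dir}]
By dyadic pigeonholing, assume that $m\le|\Theta_l|<2m$ and $R\le|\Theta_l/\Theta_l|<2R$ for all $l\in\cL$. Let $(a_1,\ldots,a_j)$ be the direction of $l$, with $a_1=1$. Split $\Theta_l$, and consider the $j+1$ copies
\[
u_i=a_i(x-y)\quad(1\le i\le j),\qquad \rho=x/y.
\]
In the case of differences, $u_i\in A_i-A_i$. In the case of sums, $u_i\in A_i+A_i$ because $l$ contains the origin.

Apply Lemma \ref{lem_ent} with $W=\cL$. We suppress errors $O_j(\varepsilon\log N)$. The vector $(u_1,\ldots,u_j)$ determines $l$, since no two lines are parallel. So \eqref{eq_ent2} gives
\[
\sum_{i=1}^j\log|A_i\pm A_i|\ge\log|\cL|+\HH(u_1\mid l)+(j-1)\log m.
\]
The conditional form of \eqref{eq_ent2}, for the copies $u_1$ and $\rho$, gives
\[
\HH(u_1\mid l)+\log R\ge\HH(x,y\mid l)+\log m\ge3\log m.
\]
Therefore $\prod_i|A_i\pm A_i|\ge N^{-O_j(\varepsilon)}|\cL|m^{j+2}/R$, as required.
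\end{proof}

For the second estimate we apply Theorem \ref{thm_ST} to the pairs that carry one fixed label.

\begin{proof}[Proof of Theorem \ref{thm_shift}]
We may assume that $n=|A|$ is large. Take disjoint $X,Y\subseteq A$ of size $\lfloor n/2\rfloor$. Put $u=x-y$ and $\rho_d=(x+d)/(y+d)$. Then
\begin{equation}\label{eq_line}
\frac yu+d\cdot\frac1u=\frac1{\rho_d-1}.
\end{equation}
In particular, $\rho_d$ and $\rho_{d'}$ determine $(x,y)$. Remove $-d$ and $-d'$ from $X$ and $Y$, and apply Lemma \ref{lem_ent} to these two copies with $|W|=1$. This proves \eqref{eq_two}.

Let $R=\max_{d\in D}|(A+d)/(A+d)|$. For each $d\in D$, apply Proposition \ref{prop} to $X\setminus\{-d\}$, $Y\setminus\{-d\}$ and the copies $u,\rho_d$, using the same set $Z$ for all $d$. We obtain functions $\pi_d$ whose masses add up to $\gg N^{-\varepsilon}|D|n^2$. Call $(d,x,y,p)$ \emph{heavy} if
\[
\pi_d(x,y,p)>N^{-2\varepsilon}Q_u(p).
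\]
The other quadruples have total mass at most $N^{-2\varepsilon}|D|n^2$, which is negligible.

For $p\in\Omega$ and $q\in\{2^{-1},2^{-2},\ldots\}$, define
\begin{align*}
\cP_{p,q}&=\{(x,y)\in X\times Y:\ q<Q_{x-y}(p)\le2q\},\\
\cL_{p,q}&=\{(d,\rho):\ d\in D,\ \rho\text{ is a value of }\rho_d,\ Q_\rho(p)\ge N^{-2\varepsilon}q\}.
\end{align*}
Let $I_{p,q}$ be the number of triples $(d,x,y)$ with $(x,y)\in\cP_{p,q}$ and $(d,x,y,p)$ heavy. By (ii), and since each $Q_\zeta$ has mass at most $1$,
\[
\sum_{p,q}qI_{p,q}\gg N^{-\varepsilon}|D|n^2,\qquad\sum_{p,q}q|\cP_{p,q}|\le n^2,\qquad\sum_{p,q}q|\cL_{p,q}|\le2N^{2\varepsilon}|D|R.
\]
So for some $(p,q)$, which we now drop from the notation, we have $I>0$ and
\[
|\cP|\ll N^\varepsilon I/|D|,\qquad|\cL|\ll N^{3\varepsilon}IR/n^2.
\]
Also $I\le N^\varepsilon n|D|$ by (iii).

Regard $(x,y)$ as the point $(y/u,1/u)$, and $(d,\rho)$ as the line $\xi+d\eta=1/(\rho-1)$. Both correspondences are injective. By (ii) and \eqref{eq_line}, there are at least $I$ incidences between $\cP$ and $\cL$. The three terms in Theorem \ref{thm_ST} lead respectively to
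\[
R\gg\frac{|D|n^2}{N^{4\varepsilon}I^{1/2}}\ge N^{-5\varepsilon}n^{3/2}|D|^{1/2},\qquad|D|\ll N^\varepsilon,\qquad R\gg N^{-3\varepsilon}n^2.
\]
Each of these implies \eqref{eq_shift}. In the second case we use \eqref{eq_two}, and in the third we use $|D|\le n$.
\end{proof}

\section{Third moments and sum-product estimates}

We quote one result, which holds in every abelian group. It is due to Zhi \cite[Theorem 1.2]{Zhi}; a slightly better exponent is given in \cite[Theorem 2]{JS}.

\begin{lemma}\label{lem_control}
For finite $A\subseteq\bC^\times$, one has $d_3^\times(A)\gtrsim|A|\,(|AA|/|A|)^{-29/17}$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm_sp}]
The first inequality is Theorem \ref{thm_dir} with $j=1$. For the second, put $\Theta_w=A\cap wT$. We must show that $\sum_w|\Theta_w|^3\lesssim|A\pm A||T|^2$. Since $\sum_w|\Theta_w|=|A||T|$, we may assume that $|T|\le|A|^2$ and ignore those $w$ with $|\Theta_w|\le1$.

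Let $m\ge2$ and $W=\{w:\ m\le|\Theta_w|<2m\}$. Split each $\Theta_w$, and apply Lemma \ref{lem_ent} to the copies $x-y$ and $\rho=x/y$. Again we suppress errors $O(\varepsilon\log N)$. By \eqref{eq_ent2},
\[
\log|A\pm A|\ge\HH(x,y)-\HH(\rho)+\log m.
\]
The pair $(x/w,y/w)$ takes at most $|T|^2$ values and determines $\rho$. Hence
\begin{align*}
\log|W|+2\log m\le\HH(w,x,y)&\le\HH(x,y)+\HH(x/w\mid\rho)\\
&\le\HH(x,y)+2\log|T|-\HH(\rho).
\end{align*}
Together these give $|W|m^3\lesssim|A\pm A||T|^2$, and we sum over dyadic $m$.

Lemma \ref{lem_control} now yields $|A\pm A|^{17}|AA|^{29}\gtrsim|A|^{63}$, which implies the last inequality.
\end{proof}

\section{Four lemmas on heights}

From now on $\varepsilon,r,N,Z$ are as in Proposition \ref{prop}, and implied constants may depend on $\varepsilon$ and $r$. Put
\[
L=\log N,\qquad\theta=\varepsilon/8,\qquad M=N^{\varepsilon/2},
\]
\[
\delta_2=M^{-1/2},\qquad\delta_1=\delta_2^{\theta/2},\qquad\delta_0=\delta_1^{\theta/6}.
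\]
Each $\delta_i$ is a fixed negative power of $N$.

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value of $\bQ$. Put $w_v=[K_v:\bQ_v]/[K:\bQ]$ and $\chi_v(z)=\log|z|_v$. Let $e_v=1$ if $v$ is archimedean, and $e_v=0$ otherwise. Then $\sum_vw_ve_v=1$, and the product formula reads $\sum_vw_v\chi_v(z)=0$ for $z\in K^\times$. The quantity
\[
\|z\|=\sum_vw_v|\chi_v(z)|
\]
is twice the logarithmic Weil height. For a non-zero sum of at most three non-zero terms, we have (see \cite[Section 1.5]{BG})
\begin{equation}\label{eq_sum}
\Big\|\sum z_i\Big\|\le\sum\|z_i\|+3.
\end{equation}

The first lemma provides the guessing rule. If a coordinate of $z/z_0$ is large, then either $z$ alone or $z_0$ alone can point to that coordinate.

\begin{lemma}\label{lem_guess}
Fix $k\ge1$. Let $\chi_p:K^\times\to\bR$ be a countable family of homomorphisms, with weights $\omega_p\ge0$, such that $[z]=(\sum_p\omega_p|\chi_p(z)|^k)^{1/k}$ is always finite. There are functions $q_z(p)\ge0$ $(z\in Z)$ with $\sum_pq_z(p)\le1$ and the following property. For every $z_0\in Z$ and $D>0$, there are numbers $g_p\ge0$ with $\sum_p\omega_pg_p^k\ll_k(LD)^k$ such that
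\[
q_z(p)\gg_k\frac{\omega_p|\chi_p(z/z_0)|^k}{L^{k+1}D^k}
\]
whenever $z\in Z$, $[z/z_0]\le D$ and $|\chi_p(z/z_0)|\ge g_p$.
\end{lemma}

\begin{proof}
Write $B(z,\rho)=\{c\in Z:[z/c]\le\rho\}$, and define
\[
q_z(p)=\frac1{1+L}\sum_{c\in Z,\ [z/c]>0}\frac1{|B(z,[z/c])|}\cdot\frac{\omega_p|\chi_p(z/c)|^k}{[z/c]^k}.
\]
Ordering the points $c$ by $[z/c]$ shows that the mass of $q_z$ is at most $(1+L)^{-1}\sum_{i\le N}1/i\le1$.

There is an integer $0\le i\le\log_2N$ such that $C=B(z_0,2iD)$ satisfies $|B(z_0,(2i+2)D)|\le2|C|$. Put $g_p=2(2\bE_{c\in C}|\chi_p(z_0/c)|^k)^{1/k}$. These numbers obey the stated bound. By Markov's inequality, at least half of the $c\in C$ have $|\chi_p(z_0/c)|\le g_p/2$. For such $c$, and $z,p$ as in the statement,
\[
|\chi_p(z/c)|\ge\tfrac12|\chi_p(z/z_0)|,\qquad[z/c]\le(2i+1)D,\qquad|B(z,[z/c])|\le2|C|.
\]
Summing over these $c$ proves the lemma.
\end{proof}

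We use two instances. Let $q'_z$ come from the family $(\chi_v)$, with weights $w_v$ and $k=1$. For the second, put
\[
\chi_p=\sum_vw_v\operatorname{sgn}\big(\chi_v(z/z')\big)\chi_v\qquad\big(p=(z,z')\in Z^2\big).
\]
Let $q''_z$ come from this family, with weights $1$ and with a fixed $k=k(\varepsilon)$ such that $N^{2/k}\le\delta_0^{-1}$. From now on $k$ and $[\,\cdot\,]$ refer to the second instance. Since $|\chi_p(z)|\le\|z\|$ for every $p$, we have
\begin{equation}\label{eq_norms}
\|z/z'\|\le[z/z']\le\delta_0^{-1}\|z/z'\|\qquad(z,z'\in Z).
\end{equation}

Now let $X-Y\subseteq Z$, and let $\alpha_i,\beta_i$ be the multipliers of $r$ given copies. To \emph{exchange} $X$ and $Y$ means to pass to the pair $(-Y,-X)$. This preserves the differences and swaps the roles of the two components of each copy.

Let $\delta\in\{\delta_0,\delta_1,\delta_2\}$. Given $y\in Y$ and a place $v$, list the numbers $\chi_v(x-y)$, $x\in X$, with multiplicity. Delete the $\lfloor\delta|X|\rfloor$ smallest and the $\lfloor\delta|X|\rfloor$ largest, and let $J_v(y)$ be the closed interval spanned by the rest. Define the \emph{tails}
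\[
t^\delta_v(x,y)=\max\big\{0,\ \operatorname{dist}(\chi_v(x-y),J_v(y))-3e_v\big\},\qquad t^\delta=\sum_vw_vt_v^\delta.
\]
Let $\tilde t^\delta_v$ and $\tilde t^\delta$ be the same quantities with $X$ and $Y$ exchanged. The tails do not change if one invertible affine map is applied to both sets.

When the tails are large, places can serve as labels.

\begin{lemma}\label{lem_tail}
Suppose that $D(y)>0$ and $\|(x-y)/(x'-y)\|\le D(y)$ for all $x,x'\in X$, $y\in Y$. Suppose also that
\[
\bE_{x,y}\,t^\delta(x,y)/D(y)\ge\delta^\theta.
\]
Then there is a finite family of triples $(v,B\times C,\gamma)$, where $B\times C\subseteq X\times Y$ is non-empty, $|B|\le\delta|X|$ and $\gamma>0$, such that
\begin{itemize}
\item[(a)] triples with the same $v$ have disjoint sets $B$ and disjoint sets $C$;
\item[(b)] $\gamma\le q'_{\alpha_i(y)(x-y)}(v)$ for all $(x,y)\in B\times C$ and all $i$;
\item[(c)] $\sum\gamma|B||C|\gg\delta^\theta L^{-4}|X||Y|$.
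\end{itemize}
\end{lemma}

\begin{proof}
Fix $x_0\in X$. For each $y$ and $i$, take $g_v^{(i)}$ from Lemma \ref{lem_guess} with $z_0=\alpha_i(y)(x_0-y)$ and $D=D(y)$. Put
\[
G_v(y)=\operatorname{dist}(\chi_v(x_0-y),J_v(y))+\sum_ig_v^{(i)}.
\]
At least half of the numbers $\chi_v(x-y)$ lie in $J_v(y)$. So the first term is at most $2\bE_x|\chi_v((x-y)/(x_0-y))|$, and $\sum_vw_vG_v(y)\ll LD(y)$.

For given $y$ and $v$, at most $2\delta|X|$ tails are non-zero. Thus the tails with $t_v^\delta(x,y)\le2G_v(y)$ contribute $O(\delta L)=o(\delta^\theta)$ to the average in the hypothesis. Replace them by zero. On each side of $J_v(y)$ the remaining tails add up to at most $\sum_ss\Delta_s$, where $s$ runs over the powers of two and $\Delta_s$ is the $s$-th largest tail on that side. Hence we can fix one side and one $s\le\delta|X|$ such that, writing $\Delta_v(y)$ for this $s$-th largest tail,
\begin{equation}\label{eq_weak}
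s\sum_{y,v}w_v\Delta_v(y)/D(y)\gg\delta^\theta L^{-1}|X||Y|.
\end{equation}

Fix $v$, and consider only those $y$ with $\Delta_v(y)>0$. We claim that there are $s$-element sets $B(y)\subseteq X$, any two of them equal or disjoint, such that
\begin{equation}\label{eq_far}
\operatorname{dist}(\chi_v(x-y),J_v(y))\ge\Delta_v(y)\qquad(x\in B(y)).
\end{equation}

Suppose first that we fixed the lower side. Let $S(y)$ consist of $s$ points of $X$ nearest to $y$. They lie within distance $\rho(y)$ of $y$, where $\log\rho(y)=\min J_v(y)-3e_v-\Delta_v(y)$. Go through the $y$ in order of increasing $\rho(y)$, and select $S(y)$ if it misses all the sets selected earlier. Every $S(y)$ meets a selected $S(y')$ with $\rho(y')\le\rho(y)$. Put $B(y)=S(y')$. Its points lie within $3^{e_v}\rho(y)$ of $y$, which gives \eqref{eq_far}.

For the upper side, let $S(y)$ consist of $s$ points farthest from $y$. They are at distance at least $\rho(y)$ from $y$, where now $\log\rho(y)=\max J_v(y)+3e_v+\Delta_v(y)$. Choose $y'$ with $\rho(y')$ maximal, and put $B(y)=S(y')$ for all $y$. Some $x'\in X$ has both $\chi_v(x'-y)\le\max J_v(y)$ and $\chi_v(x'-y')\le\max J_v(y')$. So $|y-y'|_v<(2e^{-3})^{e_v}\rho(y')$. Therefore $|x-y|_v\ge e^{-3e_v}\rho(y')$ for $x\in S(y')$, and \eqref{eq_far} follows again.

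Since $\Delta_v(y)>2G_v(y)$, we obtain from \eqref{eq_far} that
\[
|\chi_v((x-y)/(x_0-y))|\ge\Delta_v(y)/2\ge G_v(y)\qquad(x\in B(y)).
\]
Lemma \ref{lem_guess} then shows, with a suitable constant $c>0$, that
\[
q'_{\alpha_i(y)(x-y)}(v)\ge\gamma_v(y):=cL^{-2}w_v\Delta_v(y)/D(y)\qquad(x\in B(y)).
\]
For each $v$ and $B$, order the $y$ with $B(y)=B$ by decreasing $\gamma_v(y)$. Some initial segment $C$, with least value $\gamma$, has $\gamma|C|\gg L^{-1}\sum_{B(y)=B}\gamma_v(y)$. These triples satisfy (a) and (b), and (c) follows from \eqref{eq_weak}.
\end{proof}

When the tails are small, the product formula forces equidistribution. For $p\in Z^2$, put
\[
\sigma_p(x,y)=\big|\chi_p(x-y)-\bE_{x'\in X}\chi_p(x'-y)\big|.
\]

\begin{lemma}\label{lem_equi}
Let $|X|,|Y|\ge M$ and $H\ge1$. Suppose that $\|z/z'\|\le H$ for all $z,z'\in X-Y$, and that
\begin{equation}\label{eq_small}
\bE_{x,y}\,t^{\delta_i}(x,y)\le\delta_i^\theta H,\qquad\bE_{x,y}\,\tilde t^{\delta_i}(x,y)\le\delta_i^\theta H\qquad(i=1,2).
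\end{equation}
Then there is a set $\Gamma\subseteq X\times Y$ with $|\Gamma|\ge0.999|X||Y|$ such that, for all $y\in Y$ and $p\in Z^2$,
\[
\#\{x:\ (x,y)\in\Gamma,\ \sigma_p(x,y)\ge\delta_0^5H\}\le2M.
\]
\end{lemma}

\begin{proof}
After dividing $X$ and $Y$ by one element of $X-Y$, we have $\|x-y\|\le H$ for all pairs. Put $T_{i,v}=t^{\delta_i}_v+\tilde t^{\delta_i}_v$ and $T_i=\sum_vw_vT_{i,v}$. Note that $T_{2,v}\le T_{1,v}$. Recall that $\delta_1^\theta=\delta_0^6$ and $\delta_2^\theta=\delta_1^2$. Let $\Gamma$ be the set of pairs $(x,y)$ with
\[
T_1(x,y)\le C\delta_0^6H,\qquad\bE_{x'}T_1(x',y)\le C\delta_0^6H,\qquad\bE_{y'}T_2(x,y')\le C\delta_1^2H,
\]
where $C=6000$. It is large enough by Markov's inequality.

\emph{A kernel.} Let $\kappa_v(a,b,c)$ be $\frac12\log(a^2+b^2+c^2)$ if $v$ is archimedean, and $\log\max\{a,b,c\}$ otherwise. For $a>0$ and $b,c,t\ge0$, one checks that
\begin{equation}\label{eq_kappa}
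0\le\kappa_v(a,b,c)-\kappa_v(a,0,c)\le t+e_v\delta^2\qquad\text{if }b\le\delta^{e_v}e^ta.
\end{equation}
On $K\times(0,\infty)$, define $k_v((z,\rho),(z',\rho'))=\kappa_v(|z-z'|_v,\rho,\rho')$. Every finitely supported signed measure $\nu$ of total mass zero satisfies
\[
\cE_v(\nu):=-\iint k_v\,d\nu\,d\nu\ge0.
\]
For archimedean $v$, this follows from $\log a=\int_0^\infty(e^{-s}-e^{-sa})\,ds/s$ and the positive definiteness of the Gaussian kernel. For the other places, each kernel $1_{k_v\le s}$ is positive semidefinite, since $k_v\le s$ is an equivalence relation on the points with $\log\rho\le s$; now integrate over $s$. Thus $\cE_v$ and $\cE=\sum_vw_v\cE_v$ are non-negative quadratic forms.

\emph{Radii.} For $y\in Y$ and a level $\delta$, define
\[
\rho_v^-(y)=(\delta e^{-3})^{e_v}e^{\min J_v(y)},\qquad\rho_v^+(y)=(\delta e^{-3})^{-e_v}e^{\max J_v(y)}.
\]
With $t=t_v^\delta(x,y)$, we have
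\begin{equation}\label{eq_radii}
\rho_v^-(y)\le\delta^{e_v}e^t|x-y|_v,\qquad|x-y|_v\le\delta^{e_v}e^t\rho_v^+(y).
\end{equation}
Each endpoint $a$ of $J_v(y)$ satisfies $|a|\le|\chi_v(x-y)|$ for at least $\delta|X|$ values of $x$. Hence
\begin{equation}\label{eq_radsum}
\sum_vw_v|\log\rho_v^\pm(y)|\ll H/\delta.
\end{equation}
At each place, attach to every $y\in Y$ the radius $\rho_v^-(y)$ of level $\delta_2$. Attach radii to the points of $X$ in the same way, with $X$ and $Y$ exchanged. Write $\mu_F$ for the uniform probability measure on a set $F$ of points with these radii.

\emph{Large subsets have small energy.} Let $F\subseteq X$ satisfy $|F|\ge M$ and $\bE_{F\times Y}T_2\ll\delta_1^2H$. By \eqref{eq_kappa}, \eqref{eq_radii} and the product formula,
\[
\sum_vw_v\iint k_v\,d\mu_F\,d\mu_Y\le\bE_{F\times Y}T_2+2\delta_2^2\ll\delta_1^2H.
\]
For distinct $x,x'$ we have $k_v(x,x')\ge\chi_v(x-x')$, and so $\sum_vw_vk_v(x,x')\ge0$. On the diagonal we use \eqref{eq_radsum}. This gives
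\[
\sum_vw_v\iint k_v\,d\mu_F\,d\mu_F\ge-O\Big(\frac H{\delta_2M}\Big)\ge-O(\delta_1^2H),
\]
and the same holds for $\mu_Y$. Therefore $\cE(\mu_F-\mu_Y)\ll\delta_1^2H$. This applies to $F=X$ as well, so
\begin{equation}\label{eq_energy}
\cE(\mu_F-\mu_X)\ll\delta_1^2H.
\end{equation}

\emph{Testing against $y$.} Suppose that the conclusion fails for some $y$ and $p$. Then there is a set $F$, with $|F|\ge M$ and $F\times\{y\}\subseteq\Gamma$, on which the deviations have size at least $\delta_0^5H$ and a common sign. It satisfies \eqref{eq_energy}, and
\begin{equation}\label{eq_contra}
\sum_vw_v\big|\bE_{x\in F}\chi_v(x-y)-\bE_{x\in X}\chi_v(x-y)\big|\ge\delta_0^5H.
\end{equation}
Let $P^\pm=(y,\rho_v^\pm(y))$, with the radii of level $\delta_1$, and put $f_v(x)=k_v(x,P^-)-k_v(x,P^+)$. By \eqref{eq_kappa} and \eqref{eq_radii},
\[
f_v(x)=\chi_v(x-y)-\log\rho_v^+(y)+O\big(T_{1,v}(x,y)+e_v\delta_1^2\big).
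\]
The difference of the unit masses at $P^-$ and $P^+$ has $\cE_v\le\log(\rho_v^+(y)/\rho_v^-(y))$. So the Cauchy--Schwarz inequality, \eqref{eq_radsum} and \eqref{eq_energy} give
\[
\sum_vw_v\Big|\int f_v\,d(\mu_F-\mu_X)\Big|\ll(\delta_1^2H)^{1/2}(H/\delta_1)^{1/2}\le\delta_0^6H.
\]
By the definition of $\Gamma$, the error terms also contribute $O(\delta_0^6H)$. Thus the left side of \eqref{eq_contra} is $O(\delta_0^6H)$, a contradiction.
\end{proof}

The last lemma is the point at which characteristic zero is essential.

\begin{lemma}\label{lem_BZ}
Let $x_0,x_1,x_2,y,y'\in K$ be distinct. Put $a_i=(x_i-y)/(x_0-y)$ and $b_i=(x_i-y')/(x_0-y')$. Then one of $\|a_1\|,\|a_2\|,\|b_1\|,\|b_2\|$ is at least $1/80$.
\end{lemma}

\begin{proof}
The three distinct points $(a_i,b_i)$ lie on a line $\lambda a+\mu b=1$ with $\lambda\mu\ne0$. So the points $(1/a_i,1/b_i)$ lie on an irreducible conic and are not collinear. Since $a_0=b_0=1$, this means that
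\[
\Delta=(a_1^{-1}-1)(b_2^{-1}-1)-(a_2^{-1}-1)(b_1^{-1}-1)\ne0.
\]
Let $\eta_v=\max_i\max\{|\chi_v(a_i)|,|\chi_v(b_i)|\}$ and $\eta=\sum_vw_v\eta_v$. At a non-archimedean place, $|\Delta|_v\le e^{2\eta_v}$. At an archimedean place, the expression for $\Delta$ vanishes when inverses are replaced by complex conjugates. As $|z^{-1}-\bar z|\le2\eta_ve^{\eta_v}$ for each of the four numbers, we get $|\Delta|_v\le16\eta_ve^{2\eta_v}$. The product formula and Jensen's inequality give $0\le\log(16\eta)+2\eta$. Hence $\eta\ge1/20$, and the lemma follows.
\end{proof}

\section{Regularization, labels and a remark}

Lemma \ref{lem_equi} is useful only when $H$ is close to the typical height. The next lemma arranges this, or else produces large tails. Put
\[
H(X,Y)=1+\max\{\|z/z'\|:\ z,z'\in X-Y\}.
\]
The identity $x-y=(x-y_0)+(x_0-y)-(x_0-y_0)$ and \eqref{eq_sum} show that
\begin{equation}\label{eq_anchor}
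\Big\|\frac{x-y}{x_0-y_0}\Big\|\le\Big\|\frac{x-y_0}{x_0-y_0}\Big\|+\Big\|\frac{x_0-y}{x_0-y_0}\Big\|+3.
\end{equation}
A \emph{$c$-subpair} of $(X,Y)$ is a pair of subsets $X'\subseteq X$, $Y'\subseteq Y$ with $|X'|\ge c|X|$ and $|Y'|\ge c|Y|$. Call $(X,Y)$ \emph{stable} if $H(X',Y')\ge\delta_0^3H(X,Y)$ for all its $\frac12$-subpairs.

\begin{lemma}\label{lem_reg}
Let $|X|,|Y|\ge N^\varepsilon$. Either $(X,Y)$ has a stable $\frac12$-subpair or, possibly after exchanging $X$ and $Y$, it has a $\frac14$-subpair that satisfies the hypothesis of Lemma \ref{lem_tail} with $\delta=\delta_0$.
\end{lemma}

\begin{proof}
Let $H_0$ be the least value of $H$ on $\frac14$-subpairs, attained at $(X',Y')$. A $\frac12$-subpair with $H\le\delta_0^{-3}H_0$ is stable, so assume that there is none. After an affine change of variable, $1\in X'$ and $0\in Y'$. Then $\|x\|\le H_0$ on $X'$.

Put $\Lambda=\delta_0^{-3}H_0/5$. If $\|x\|\le\Lambda$ on at least half of $X$ and $\|1-y\|\le\Lambda$ on at least half of $Y$, then \eqref{eq_anchor} gives a $\frac12$-subpair with $H\le4\Lambda+7\le5\Lambda$, which we have excluded. By symmetry, we may therefore assume that $Y''=\{y\in Y:\|1-y\|>\Lambda\}$ contains at least half of $Y$.

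We work with the pair $(X',Y'')$. By \eqref{eq_sum}, we have $\|x-y\|=\|1-y\|+O(H_0)$ on it. So we may take $D(y)=3\|1-y\|$. Fix $y\in Y''$, and let $a_v=\min J_v(y)$. The $\lfloor\delta_0|X'|\rfloor+1$ points of $X'$ nearest to $y$ give $\gg\delta_0^2|X'|^2$ pairs $x\ne x'$ with $\chi_v(x-x')\le a_v+e_v$. Since $\|x-x'\|\ll H_0$ for all distinct $x,x'\in X'$, it follows that
\[
\sum_vw_v\max\{-a_v,0\}\ll\delta_0^{-2}H_0.
\]
Moreover, $t_v^{\delta_0}(x,y)\ge\max\{-\chi_v(x-y),0\}-\max\{-a_v,0\}-3e_v$. Summing over $v$ with the product formula, we obtain
\[
t^{\delta_0}(x,y)\ge\tfrac12\|x-y\|-O(\delta_0^{-2}H_0)\ge D(y)/9
\]
for every $x\in X'$. This is more than Lemma \ref{lem_tail} requires.
\end{proof}

A stable pair with small tails can be labelled in one step.

\begin{lemma}\label{lem_term}
Let $(X,Y)$ be stable, with $|X|,|Y|\ge N^\varepsilon/2$. Suppose that \eqref{eq_small} holds with $H=H(X,Y)$. Then, possibly after exchanging $X$ and $Y$, there is a function $\pi_0\ge0$ on $X\times Y\times Z^2$, of total mass $\gg L^{-k-2}|X||Y|$, such that
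\[
\pi_0(x,y,p)\le q''_{\alpha_i(y)(x-y)}(p)\qquad\text{for all }x,y,p,i,
\]
and such that, for each $y$ and $p$, at most $2M$ points $x$ have $\pi_0(x,y,p)>0$.
\end{lemma}

\begin{proof}
Let $S(x,y)=(\sum_p\sigma_p(x,y)^k)^{1/k}$, and define $\tilde S$ by exchanging $X$ and $Y$. By \eqref{eq_norms} and Minkowski's inequality, $S\le\delta_0^{-1}H$ and
\begin{equation}\label{eq_S}
\Big\|\frac{x-y}{x'-y}\Big\|\le\Big[\frac{x-y}{x'-y}\Big]\le S(x,y)+S(x',y).
\end{equation}
Put $h=10^{-4}\delta_0^3H$, and call a pair \emph{small} if $S<h$ and $\tilde S<h$ there.

We claim that at least $1\%$ of the pairs are not small. Suppose otherwise. Then some $3\times2$ subgrid consists of small pairs, so Lemma \ref{lem_BZ} and \eqref{eq_S} give $h\ge1/160$. There is also a small pair $(x_0,y_0)$ such that at least half of the pairs $(x,y_0)$ and at least half of the pairs $(x_0,y)$ are small. By \eqref{eq_anchor} and \eqref{eq_S}, these $x$ and $y$ form a $\frac12$-subpair $(X',Y')$ with $H(X',Y')\le8h+7<10^4h$. This contradicts stability.

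After a possible exchange, $S\ge h$ on at least $0.5\%$ of the pairs, and hence on $\gg|X||Y|$ pairs of the set $\Gamma$ from Lemma \ref{lem_equi}. By dyadic pigeonholing, there is some $D\ge2h$ such that the sets
\[
X_y=\{x:\ (x,y)\in\Gamma,\ D/4<S(x,y)\le D/2\}
\]
satisfy $\sum_y|X_y|\gg|X||Y|/L$. Discard the $y$ for which $|X_y|$ is less than half its average. This preserves the bound, and now $|X_y|\gg|X|/L$.

Fix a remaining $y$ and some $x_0\in X_y$. By \eqref{eq_S}, we have $[(x-y)/(x_0-y)]\le D$ on $X_y$. Take $g_p^{(i)}$ from Lemma \ref{lem_guess} with $z_0=\alpha_i(y)(x_0-y)$, and put $G_p=\sigma_p(x_0,y)+\sum_ig_p^{(i)}$. Then $\sum_pG_p^k\ll(LD)^k$. Define
\[
\pi_0(x,y,p)=\frac{c\,\sigma_p(x,y)^k}{L^{k+1}D^k}\qquad\text{if }x\in X_y\text{ and }\sigma_p(x,y)\ge\max\{\delta_0^5H,2G_p\},
\]
and $\pi_0=0$ otherwise. On the support we have $|\chi_p((x-y)/(x_0-y))|\ge\sigma_p(x,y)/2\ge G_p$. So Lemma \ref{lem_guess} gives the required upper bound when $c>0$ is small. The bound on the support comes from Lemma \ref{lem_equi}.

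It remains to estimate the mass. The full sum $\sum_{x\in X_y}\sum_p\sigma_p(x,y)^k$ is at least $|X_y|(D/4)^k$. The terms with $\sigma_p<\delta_0^5H$ contribute at most
\[
|X_y|N^2(\delta_0^5H)^k\le|X_y|(\delta_0^4H)^k=o(|X_y|D^k).
\]
By Lemma \ref{lem_equi}, the terms with $\delta_0^5H\le\sigma_p<2G_p$ contribute at most
\[
2M\sum_p(2G_p)^k\ll M(LD)^k=o(|X_y|D^k).
\]
Hence $\sum_{x,p}\pi_0(x,y,p)\gg L^{-k-1}|X_y|$, and we sum over $y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
Our alphabet is the disjoint union of $Z^2$ and the set of places of $K$. Let $\Omega$ be the set of finite words in it, including the empty word. Extend $q'_z$ and $q''_z$ by zero to the whole alphabet. For $\zeta=(z_1,z_2)$, put
\[
q_\zeta=\tfrac14\big(q'_{z_1}+q''_{z_1}+q'_{z_2}+q''_{z_2}\big),\qquad Q_\zeta(p_1\cdots p_s)=2^{-s-1}q_\zeta(p_1)\cdots q_\zeta(p_s).
\]
Each $Q_\zeta$ has mass at most $1$. It is symmetric in $z_1$ and $z_2$, so we are free to exchange $X$ and $Y$.

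By induction on $|X||Y|$, we construct $\pi$ satisfying (ii), (iii) and
\begin{equation}\label{eq_ind}
\sum_{x,y,p}\pi(x,y,p)\ge N^{-\varepsilon/2}(|X||Y|)^{1-2\theta}.
\end{equation}
This implies (i), because $|X|,|Y|\le N$ and $4\theta=\varepsilon/2$.

If $\min\{|X|,|Y|\}\le N^\varepsilon$, let $\pi$ be $1/2$ at the empty word and $0$ at all other words. Otherwise apply Lemma \ref{lem_reg}. Suppose that it gives a stable $\frac12$-subpair which satisfies \eqref{eq_small}. Then take $\pi=\pi_0/16$ on words of one letter, with $\pi_0$ from Lemma \ref{lem_term}. In both cases all the requirements hold.

In every other case Lemma \ref{lem_tail} applies, after a possible exchange, to a $\frac14$-subpair and some $\delta\in\{\delta_0,\delta_1,\delta_2\}$. (For a stable subpair that violates \eqref{eq_small}, take $D(y)$ to be its value of $H$.) For each resulting triple $(v,B\times C,\gamma)$, restrict the copies to $B\times C$, and let $\pi_{B,C}$ be given by the induction hypothesis. Define
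\[
\pi(x,y,vp)=\frac\gamma8\,\pi_{B,C}(x,y,p)\qquad\big((x,y)\in B\times C,\ p\in\Omega\big),
\]
and $\pi=0$ elsewhere. By Lemma \ref{lem_tail}(a), this is well defined and inherits (iii). Since $Q_\zeta(vp)=\frac12q_\zeta(v)Q_\zeta(p)$, part (b) gives (ii). Finally, $|B||C|\le\delta|X||Y|$, so by part (c) the mass of $\pi$ is at least
\[
\frac{N^{-\varepsilon/2}}{8(\delta|X||Y|)^{2\theta}}\sum\gamma|B||C|\gg\delta^{-\theta}L^{-4}\cdot N^{-\varepsilon/2}(|X||Y|)^{1-2\theta}.
\]
The factor $\delta^{-\theta}L^{-4}$ tends to infinity with $N$. This proves \eqref{eq_ind} and closes the induction.
\end{proof}

\begin{remark}\label{rem}
Proposition \ref{prop} needs the whole of $X\times Y$, and it labels only a proportion $N^{-\varepsilon}$ of the pairs. When $AA$ is small but $A/A$ is not, the pairs with a popular ratio may form a much sparser graph, which the labels could miss. For this reason we do not prove $|A+A||AA|\gtrsim|A|^3$. For the same reason we obtain nothing on the Balog--Wooley conjecture \cite{BW} studied in \cite{Xue}.
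\end{remark}

\begin{thebibliography}{99}

\bibitem{BW} A. Balog and T. D. Wooley, \emph{A low-energy decomposition theorem}, Q. J. Math. 68 (2017), 207--226.

\bibitem{BZ} F. Beukers and D. Zagier, \emph{Lower bounds of heights of points on hypersurfaces}, Acta Arith. 79 (1997), 103--111.

\bibitem{Blo} T. F. Bloom, \emph{Control and its applications in additive combinatorics}, arXiv:2501.09470.

\bibitem{BSSZ} T. F. Bloom, W. Sawin, C. Schildkraut and D. Zhelezov, \emph{The sum-product conjecture is false for real numbers}, arXiv:2605.28781.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge Univ. Press, 2006.

\bibitem{Ele} G. Elekes, \emph{On the number of sums and products}, Acta Arith. 81 (1997), 365--367.

\bibitem{ES} P. Erd\H os and E. Szemer\'edi, \emph{On sums and products of integers}, in: Studies in Pure Mathematics, Birkh\"auser, 1983, 213--218.

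\bibitem{FRT} J. Fakcharoenphol, S. Rao and K. Talwar, \emph{A tight bound on approximating arbitrary metrics by tree metrics}, J. Comput. System Sci. 69 (2004), 485--497.

\bibitem{FHZ} S. Fang, D. He and X. Zhu, \emph{Products of translates: bounds and constructions}, arXiv:2611.30174.

\bibitem{FRL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution quantitative des points de petite hauteur sur la droite projective}, Math. Ann. 335 (2006), 311--361.

\bibitem{JS} X. Jia and J. Shen, \emph{Bounds for the real sum-product exponent}, arXiv:2612.49722.

\bibitem{KS} S. V. Konyagin and I. D. Shkredov, \emph{On sum sets of sets having small product set}, Proc. Steklov Inst. Math. 290 (2015), 288--299.

\bibitem{OAI} OpenAI, \emph{The weak pinned planar distance theorem}, preprint, 2026, github.com/openai/math.

\bibitem{RSW} O. Roche-Newton, C. Schildkraut and A. Warren, \emph{More sum-product type counterexamples: products with shifts and $AA+A$}, arXiv:2606.24583.

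\bibitem{Sol09} J. Solymosi, \emph{Bounding multiplicative energy by the sumset}, Adv. Math. 222 (2009), 402--408.

\bibitem{ST} E. Szemer\'edi and W. T. Trotter, \emph{Extremal problems in discrete geometry}, Combinatorica 3 (1983), 381--392.

\bibitem{Toth} C. D. T\'oth, \emph{The Szemer\'edi--Trotter theorem in the complex plane}, Combinatorica 35 (2015), 95--126.

\bibitem{Xue} B. Xue, \emph{Asymmetric estimates and the sum-product problems}, arXiv preprint, 2020.

\bibitem{Zahl} J. Zahl, \emph{A Szemer\'edi--Trotter type theorem in $\bR^4$}, Discrete Comput. Geom. 54 (2015), 513--572.

\bibitem{Zhi} Y. Zhi, \emph{Expansion estimates via double-popular-sum methods and weighted collisions}, arXiv:2612.25515.

\end{thebibliography}

\end{document}
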